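\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{procedure}[theorem]{Procedure}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\dist}{dist}

\title{On the $\NP$-Hardness of Approximating Realizable Ordinal Embeddings\\ and the Rank of Partial Sign Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that low-dimensional embeddings are hard to learn from comparisons, even when the data contains no errors. For every $d$ and $\eps>0$, given distance comparisons that are all satisfied by points in $\R^4$, it is $\NP$-hard to satisfy a fraction $1/2+\eps$ of them in $\R^d$. A random embedding satisfies one half. Hardness of this strength was known only for inconsistent data.

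The result follows from one about partial sign matrices: given such a matrix of sign-rank $5$, it is $\NP$-hard to match a fraction $1/2+\eps$ of its entries with rank $d$. It is also $\NP$-hard to distinguish sign-rank $2$ from sign-rank above $d$. The reductions start from the recent $2$-to-$1$ theorem with perfect completeness. The main tool extends the bucketing lemma of Austrin, Manokaran and Wenner from orderings to point sets in $\R^d$.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the problem of placing objects in a low-dimensional space when only comparisons between their distances are known. An instance of \textsc{Ordinal Embedding} is a set of $n$ items and a weighted list of \emph{triplets} $(a,b,c)$, each asserting that $a$ is closer to $b$ than to $c$. The goal is to map the items to $\R^d$ so as to satisfy as much weight as possible. This problem underlies non-metric multidimensional scaling and contrastive learning. An instance is \emph{realizable} in $\R^r$ if some map to Euclidean $\R^r$ satisfies every triplet.

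A close relative concerns \emph{partial sign matrices}, whose entries are $+1$, $-1$ or unspecified. The \emph{sign-rank} of such a matrix is the least rank of a real matrix that has the specified signs. Up to an additive one, it is the least dimension in which the columns can be represented by points and the rows by halfspaces. Sign-rank also characterizes unbounded-error communication complexity~\cite{PS86}.

Both problems have trivial algorithms. A random embedding in the line satisfies half of the triplets in expectation, and one of the two constant matrices matches half of the signs. At the other extreme, any consistent set of triplets can be satisfied in dimension $n-1$ by perturbing a regular simplex~\cite{BL05}. The question is what can be done in between. Suppose that the data is exactly realizable in a fixed dimension, and that we may use any larger constant dimension. Can we do better than guessing?

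The known hardness results do not answer this. Deciding whether the sign-rank is at most $3$ is $\NP$-hard~\cite{BFGJK09,BK15}, and gap versions of planar realizability problems are studied in~\cite{DHKMV26}, but these results concern one fixed dimension. For matrix completion there are results that allow the rank to grow~\cite{HMRW14,CH25}, but they use the numerical values of the entries. The closest work is that of Arvanitakis, Chatziafratis and Luo~\cite{ACL26}. They show that it is Unique-Games-hard to satisfy a fraction $1/2+\eps$ of the triplets, in any dimension, when a fraction $1-\eps$ can be satisfied. Their reduction is from \textsc{Maximum Acyclic Subgraph}, and it needs the inconsistent triplets, since an acyclic digraph can be sorted. To our knowledge, even the sign-rank of a partial matrix was not known to be hard to approximate within every constant factor.

\subsection{Results}

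We show that guessing is optimal. Table~\ref{tab} compares our results with earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{llll}
Problem & Easy & Known hardness & This work\\ \hline
Partial sign-rank & rank $1$ & $3$ vs.\ $4$~\cite{BFGJK09,BK15} & $2$ vs.\ any $d$\\
Sign agreement, rank $d$ & $1/2$ & exact agreement~\cite{BFGJK09,BK15} & $1$ vs.\ $1/2+\eps$\\
Triplets in $\R^d$ & $1/2$ & $1-\eps$ vs.\ $1/2+\eps$~\cite{ACL26} & $1$ vs.\ $1/2+\eps$
\end{tabular}
\caption{Earlier results and ours. In the last two rows our satisfiable instances have rank $5$ and dimension $4$, whatever $d$ is.}\label{tab}
\end{table}

\begin{theorem}\label{thm:agree}
For every $d$ and $\eps>0$, it is $\NP$-hard to distinguish weighted partial sign matrices of sign-rank at most $5$ from those with which no matrix of rank at most $d$ agrees in sign on more than a fraction $1/2+\eps$ of the weight.
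\end{theorem}

If all entries must be matched, the promised rank can be lowered to $2$. This is optimal, since sign-rank $1$ is a system of linear equations modulo $2$.

\begin{theorem}\label{thm:exact}
For every $d$, it is $\NP$-hard to distinguish partial sign matrices of sign-rank at most $2$ from those of sign-rank greater than $d$.
\end{theorem}

Both theorems remain true if the solution may be any Boolean function of $d$ sign matrices of sign-rank $d$. As a result, the hardness of \textsc{Ordinal Embedding} does not depend on how the solution measures distance.

\begin{theorem}\label{thm:triplets}
Fix $d$, $\eps>0$ and a semi-algebraic function $D\colon\R^d\times\R^d\to\R$. Say that a map $\phi$ to $\R^d$ satisfies $(a,b,c)$ if $D(\phi(a),\phi(b))<D(\phi(a),\phi(c))$. It is $\NP$-hard to distinguish
\begin{enumerate}
\item instances realizable in $\R^4$ from those in which no map to $\R^d$ satisfies more than a fraction $1/2+\eps$ of the weight;
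\item instances realizable in $\R^2$ from those in which no map to $\R^d$ satisfies all triplets.
\end{enumerate}
\end{theorem}

This covers $\ell_p$ distances for rational $p$ and $p=\infty$, cosine similarity, and any fixed ReLU network applied to the two vectors.

We reduce from $2$-to-$1$ games with perfect completeness, whose hardness is proved in the 2026 preprint~\cite{OAI26}. Starting instead from the $4$-to-$1$ theorem of Fei, Minzer and Wang~\cite{FMW26} gives Theorem~\ref{thm:agree} with rank $7$ and Theorem~\ref{thm:triplets}(1) with $\R^6$. Our sign matrices are partial, and we make no claim about fully specified ones.

\subsection{Proof Overview}

The reduction uses long codes, in the manner of the coloring reductions of~\cite{DMR09,GS20}. A row is a string $x$ of halfspaces and a column is a string $w$ of points. To generate an entry we pick a sign $b$. In each coordinate we then pick the halfspace so that its boundary passes just beside the corresponding points, leaving them on side $b$. Reading any one coordinate recovers $b$. But the displacement is so small that the distributions for $b=+1$ and $b=-1$ have almost the same second moments.

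The difficulty is that a solution assigns arbitrary real vectors to the rows and columns, while the tools for analyzing long codes need a finite range. Austrin, Manokaran and Wenner~\cite{AMW13} met this difficulty for orderings. Building on~\cite{GMR08}, they cut an ordering into $\Gamma$ buckets of equal mass. Only $2\Gamma$ pairs of buckets overlap, and hypercontractivity bounds the probability of each pair by $\Gamma^{-1-\theta}$. So the buckets almost always decide the outcome of the test. Importantly, their $\Gamma$ may be much larger than the alphabet.

We take this idea to $\R^d$. The union bound no longer works, because about $\Gamma^{2-1/d}$ pairs of buckets can be undecided and $\theta$ is tiny. Instead we argue by induction on $d$. If the buckets of $d$ correlated points often met a common hyperplane, then two conditionally independent $(d-1)$-tuples would often span nearly the same hyperplane. The one-dimensional argument, applied to the slope of that hyperplane, rules this out. For independent points, such partitions are known from semi-algebraic regularity~\cite{APPRS05,FGLNP12}. Our queries are strongly correlated, and that is the case we need.

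After bucketing, the invariance principle replaces the test by a Gaussian one with the same second moments, unless the tables decode to a good labeling. Among Gaussians there is room for something that no single coordinate allows. We can sample $s$ rows and $s$ columns so that all $s^2$ pairs are tested with \emph{independent} random signs. A solution that beat $1/2$ would then give a low-rank matrix correlated with a random one, which is impossible by counting.

\paragraph{Organization.} Section~\ref{sec:prelim} collects definitions and cited facts. Section~\ref{sec:general} gives the reduction and states its soundness. Section~\ref{sec:apps} deduces the three theorems, and Section~\ref{sec:analysis} proves the soundness.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\Delta_\Gamma\subset\R^\Gamma$ for the probability simplex. Signs $\pm1$ are shortened to $\pm$ in subscripts.

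\subsection{Sign Matrices}

An \emph{instance} is a distribution over triples (row, column, sign). The \emph{value} of a full sign matrix $M$ is the probability that $M$ has the given sign at the given position. We say that $M$ has \emph{complexity at most $d$} if
\[
M(x,w)=\Phi\big(\sgn\ip{f_1(x)}{g_1(w)},\dots,\sgn\ip{f_d(x)}{g_d(w)}\big),
\]
where $\Phi\colon\{\pm1\}^d\to\{\pm1\}$, the maps $f_\ell,g_\ell$ take values in $\R^d$, and no inner product is zero. A real matrix of rank at most $d$ can be perturbed to remove its zeros while keeping its other signs and the bound on its rank. It therefore suffices to prove soundness against matrices of complexity at most $d$. We assume $d\ge2$ throughout.

\begin{fact}[Warren~\cite{War68}; see~\cite{AFR85}]\label{fact:count}
For $s\ge2d$, at most $(4es/d)^{2ds}$ full $s\times s$ sign matrices have sign-rank at most $d$. Hence, for fixed $\Phi$, at most $(4es)^{2d^2s}$ have complexity at most $d$.
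\end{fact}

\subsection{Label Cover and Inapproximability}

A \emph{$t$-to-$1$ game} consists of a bipartite multigraph $(U,V,E)$, label sets $L$ and $R$, and for each edge $e$ a map $\pi_e\colon R\to L$ under which every label has at most $t$ preimages. A labeling $\lambda$ gives the vertices of $U$ labels in $L$ and those of $V$ labels in $R$. It satisfies $e=(u,v)$ if $\pi_e(\lambda(v))=\lambda(u)$. The value of the game is the largest fraction of edges that a labeling satisfies.

\begin{theorem}[\cite{OAI26} for $t=2$; \cite{FMW26} for $t=4$]\label{thm:games}
For every $\delta>0$ there are label sets $L,R$ for which it is $\NP$-hard to distinguish $t$-to-$1$ games of value $1$ from those of value at most $\delta$.
\end{theorem}

\subsection{Primer on Real Analysis}

Let $\Omega$ be a finite probability space of full support. Fix an orthonormal basis $1,\chi_1,\dots,\chi_{|\Omega|-1}$ for its functions, and put $\chi=(\chi_1,\chi_2,\dots)$. Every $F\colon\Omega^L\to\R^\Gamma$ is a multilinear polynomial in the vectors $\chi(x_i)$. Write $F=\sum_{S\subseteq L}F_S$, where $F_S$ collects the monomials that involve exactly the coordinates in $S$. These parts are orthogonal for the norm $\|F\|_2^2=\E|F(x)|^2$. The noise operator $F\mapsto\sum_S(1-\gamma)^{|S|}F_S$ is an averaging operator. The low-degree influences are
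\[
\Inf_i^{\le k}(F)=\sum_{S\ni i,\ |S|\le k}\|F_S\|_2^2 .
\]
If $F$ takes values in $\Delta_\Gamma$, then each is at most $1$ and their sum is at most $k$.

A pair $(X,Y)$ of finite random variables is \emph{connected} if the bipartite graph formed by its support is connected. This holds exactly when its maximal correlation is less than $1$. We use three forms of hypercontractivity.

\begin{fact}[Ahlswede and G\'acs~\cite{AG76}]\label{fact:sse}
If $(X,Y)$ is connected, there is $\theta>0$ such that for all $n$ and all $[0,1]$-valued $\varphi$,
\[
\E\big[\E[\varphi(X^n)\mid Y^n]^2\big]\le(\E\,\varphi(X^n))^{1+\theta}.
\]
Here $(X^n,Y^n)$ consists of $n$ independent copies of $(X,Y)$.
\end{fact}

\begin{fact}[see~\cite{MOO10}]\label{fact:moment}
Let $Q$ be a multilinear polynomial of degree at most $k$ in independent vectors, each of which is either a copy of $\chi(x_i)$ or a standard Gaussian vector. Then $\|Q\|_3\le C\|Q\|_2$, where $C$ depends only on $k$, $\Omega$ and the dimension of the range.
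\end{fact}

\begin{fact}[Borell~\cite{Bor82}]\label{fact:reverse}
Let $X,W$ be jointly Gaussian, each standard, with cross-covariance of operator norm at most $\rho<1$. For $[0,1]$-valued $\varphi,\psi$,
\[
\E[\varphi(X)\psi(W)]\ge(\E\varphi(X)\cdot\E\psi(W))^{1/(1-\rho)}.
\]
\end{fact}

The last fact is reverse hypercontractivity with both exponents equal to $1-\rho$, applied in the singular bases of the cross-covariance.

\section{A General Hardness Result}\label{sec:general}

The reduction is parametrized by a pair of finite distributions.

\begin{definition}
A \emph{$(t,r,\rho,\eta)$-base}, where $\rho<1$, consists of finite sets $\Omega,\Lambda\subset\R^r$ and distributions $\mu_+,\mu_-$ of $(x,w_1,\dots,w_t)\in\Omega\times\Lambda^t$ with the following properties.
\begin{enumerate}
\item[(B1)] On the support of $\mu_b$ we have $b\ip{x}{w_j}>0$ for all $j$.
\item[(B2)] The law of $x$ is the same under $\mu_+$ and $\mu_-$. The $w_j$ are independent of each other, with one law that depends on neither $j$ nor $b$. Both laws have full support.
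\item[(B3)] For all $\varphi\colon\Omega\to\R$ and $\psi\colon\Lambda^t\to\R$ of mean $0$ and variance $1$,
\[
|\E_{\mu_b}[\varphi\psi]|\le\rho\qquad\text{and}\qquad|\E_{\mu_+}[\varphi\psi]-\E_{\mu_-}[\varphi\psi]|\le2\eta .
\]
\end{enumerate}
\end{definition}

Let $\mu_0$ be the \emph{decoupled} distribution, in which $x$ is independent of $(w_1,\dots,w_t)$. Fix orthonormal bases $1,\chi$ for $\Omega$ and $1,\chi'$ for $\Lambda^t$, and put $T_b=\E_{\mu_b}[\chi\,\chi'^{\top}]$. Then $T_0=0$, and (B3) says that $\|T_\pm\|\le\rho$ and $\|T_+-T_-\|\le2\eta$.

\subsection{Dictatorship Test}

\begin{procedure}[Test distribution $\mathcal T_b^\pi$, for $b\in\{+,-,0\}$ and $\pi\colon R\to L$]\
\begin{enumerate}
\item For each $i\in L$ independently, draw $(x_i,w_{i,1},\dots,w_{i,t})$ from $\mu_b$.
\item If $j$ is the $k$-th element of $\pi^{-1}(i)$, set $w_j=w_{i,k}$. Discard the unused $w_{i,k}$.
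\item Output $(x,w)\in\Omega^L\times\Lambda^R$.
\end{enumerate}
\end{procedure}

By (B2), the laws of $x$ and of $w$ are product measures that depend on neither $b$ nor $\pi$. We add no noise, as that would destroy perfect completeness.

The Gaussian counterpart of the test is the following distribution $\mathcal N_b$. It consists of standard Gaussian vectors $X=(X_i)_{i\in L}$ and $W=(W_i)_{i\in L}$, where the pairs $(X_i,W_i)$ are independent and jointly Gaussian with $\E[X_iW_i^\top]=T_b$.

\subsection{Reduction from Label Cover}

\begin{procedure}[Reduction]\label{proc:red}
Given a $t$-to-$1$ game, output the instance with rows $U\times\Omega^L$ and columns $V\times\Lambda^R$ that is sampled as follows. Pick an edge $e=(u,v)$ and a sign $b\in\{+,-\}$ uniformly, and draw $(x,w)$ from $\mathcal T_b^{\pi_e}$. Require the sign $b$ in row $(u,x)$ and column $(v,w)$.
\end{procedure}

\begin{lemma}[Completeness]\label{lem:complete}
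If the game has value $1$, the rows can be assigned vectors in $\Omega$ and the columns vectors in $\Lambda$ so that every required sign is the sign of the inner product. In particular, the sign-rank is at most $r$.
\end{lemma}
\begin{proof}
Given a satisfying labeling $\lambda$, assign $x_{\lambda(u)}$ to $(u,x)$ and $w_{\lambda(v)}$ to $(v,w)$, and use (B1).
\end{proof}

For fixed $L,R$ and a fixed base, there are finitely many test distributions. We hardwire rational approximations with the same supports, which changes every value by an arbitrarily small amount. The reduction then runs in polynomial time.

If some position is required to have both signs, the game is unsatisfiable by Lemma~\ref{lem:complete}. In that case we output a fixed full matrix on which every matrix of complexity at most $d$ has value at most $1/2+\eps$. A large random matrix has this property by Fact~\ref{fact:count}. So the output is always a weighted partial sign matrix.

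The next theorem says that, for a game of small value, a solution of bounded complexity can be simulated in Gaussian space. It is proved in Section~\ref{sec:analysis}. For an edge $e=(u,v)$, write $M_e(x,w)$ for the entry of $M$ in row $(u,x)$ and column $(v,w)$.

\begin{theorem}[Soundness]\label{thm:sound}
For every base, $d$ and $\eps>0$ there is $\Gamma$ such that for every $\xi>0$ there is $\delta>0$ with the following property. Suppose that the game has value at most $\delta$ and that $M$ has complexity at most $d$. Then for all but a fraction $\eps$ of the edges $e$ there are
\begin{itemize}
\item a $\Gamma\times\Gamma$ sign matrix $K$ of complexity at most $d$ and a set $H\subseteq[\Gamma]^2$, and
\item $\Delta_\Gamma$-valued functions $\tilde F(X)$ and $\tilde G(W)$,
\end{itemize}
such that the distributions $P_b(a,c)=\E_{\mathcal N_b}[\tilde F_a(X)\tilde G_c(W)]$ on $[\Gamma]^2$ satisfy, for all $b\in\{+,-,0\}$ and $\sigma\in\{+,-\}$,
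\begin{align}
P_b(H)&\ge1-\eps-\xi,\label{eq:s1}\\
\Pr_{\mathcal T_b^{\pi_e}}[M_e(x,w)=\sigma]&\ge P_b(H\cap\{K=\sigma\})-\xi.\label{eq:s2}
\end{align}
\end{theorem}

\section{Applications of the General Result}\label{sec:apps}

\subsection{Hardness of Sign Agreement}

We need a base in which $\eta$ is as small as we like while $r$ and $\rho$ stay fixed.

\begin{proposition}\label{prop:sphere}
For every $t\ge2$ there is $\rho<1$ such that a $(t,t+3,\rho,\eta)$-base exists for every $\eta>0$. Moreover, every vector of $\Lambda$ has last coordinate $1$, and no vector of $\Omega$ vanishes on the first $t+2$ coordinates.
\end{proposition}

\begin{proof}
\emph{A continuous base.} Let $w=(w_1,\dots,w_t)$ be independent uniform points on the unit sphere of $\R^{t+2}$. Almost surely they are linearly independent. Their span then contains a unique unit vector $m$ with $\ip m{w_1}=\dots=\ip m{w_t}=\kappa>0$. Let $z$ be uniform on the unit circle orthogonal to the span. For a small angle $\alpha>0$, put
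\[
x=z\cos\alpha+b\,m\sin\alpha,\qquad\text{so that}\qquad b\ip x{w_j}=\kappa\sin\alpha .
\]
The construction is invariant under orthogonal maps, so $x$ is uniform and independent of $\kappa$.

To prepare for rounding when $\kappa$ is small, we add a tie-breaking sign $o$. Take a small $\kappa_0>0$ and let $\beta=\Pr[\kappa\le\kappa_0]$, which tends to $0$ with $\kappa_0$. If $\kappa\le\kappa_0$, set $o=b$. Otherwise choose $o$ by a fresh coin with $\E[bo]=-\beta/(1-\beta)$. Then $o$ is a uniform sign independent of $x$, for both values of $b$.

\emph{Correlations.} For bounded $\varphi$ on the sphere, let $B_b\varphi=\E[\varphi(x)\mid w]$ when the sign is $b$. Let $k_\varphi(c)$ be the mean of $\varphi(x)\varphi(x')$ over uniform pairs with $\ip x{x'}=c$. Both points of such a pair are uniform, so $|k_\varphi(c)|\le\|\varphi\|_2^2$.

Draw $x$ and $x'$ independently given $w$, with signs $b$ and $b'$. Their joint law is invariant under orthogonal maps, and
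\[
\ip x{x'}=\cos^2\alpha\cos\vartheta+bb'\sin^2\alpha
\]
with $\vartheta$ uniform on $[0,\pi]$. Call the law of this inner product $\nu_{bb'}$. Then $\E[B_b\varphi\cdot B_{b'}\varphi]=\int k_\varphi\,d\nu_{bb'}$. As $\alpha\to0$, the densities of $\nu_+$ and $\nu_-$ converge in $L^1$ to that of the law $\nu_0$ of $\cos\vartheta$. In particular,
\begin{equation}\label{eq:close}
\|B_+\varphi-B_-\varphi\|_2^2=2\int k_\varphi\,d(\nu_+-\nu_-)\le2\|\nu_+-\nu_-\|_1\,\|\varphi\|_2^2 .
\end{equation}
Let $\nu_*$ be the law of the inner product of two independent uniform points. Its density is bounded, while that of $\nu_0$ is at least $1/\pi$. So $\nu_0\ge c_t\nu_*$ for some $c_t\in(0,1)$. If $\varphi$ has mean zero then $\int k_\varphi\,d\nu_*=0$, and hence
\begin{equation}\label{eq:gap}
\|B_b\varphi\|_2^2\le(1-c_t+\|\nu_+-\nu_0\|_1)\,\|\varphi\|_2^2 .
\end{equation}

Now write a function of $(x,o)$ as $\varphi=\varphi_0(x)+o\,\varphi_1(x)$, so that $\|\varphi\|_2^2=\|\varphi_0\|_2^2+\|\varphi_1\|_2^2$. With $h(\kappa)=\E[o\mid\kappa]$ we have
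\[
\E[\varphi\mid w]=B_b\varphi_0+h(\kappa)\,B_b\varphi_1 .
\]
By Jensen's inequality and the independence of $x$ and $\kappa$, the second term has squared norm at most $\E[h^2]\,\|\varphi_1\|_2^2=\frac{\beta}{1-\beta}\|\varphi_1\|_2^2$. Together with \eqref{eq:close} and \eqref{eq:gap}, this gives (B3) with $\rho=1-c_t/4$ and the given $\eta$, once $\alpha$ and $\kappa_0$ are small enough.

\emph{Rounding.} Let $\zeta=\frac12\kappa_0\sin\alpha$. Partition the sphere into finitely many pieces of positive measure and diameter less than $\zeta/2$. Let $\hat y$ denote a fixed point in the piece containing $y$. The base consists of the vectors $(\hat x,\zeta o)$ and $(\hat w_j,1)$. Properties (B2) and (B3) pass to functions of the variables, so they still hold. Finally,
\[
b\,(\ip{\hat x}{\hat w_j}+\zeta o)>\kappa\sin\alpha-\zeta+\zeta\,bo\ge0 .
\]
The last step uses $bo=1$ if $\kappa\le\kappa_0$, and $\kappa\sin\alpha>2\zeta$ otherwise. This is (B1).
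\end{proof}

Next we show that the Gaussian test for such a base cannot be passed noticeably more than half of the time.

\begin{lemma}\label{lem:plant}
Let $s\ge2d$ and $\eta\le(1-\rho)/s$. Let $K$ have complexity at most $d$, and let $P_b$ be defined from any $\tilde F,\tilde G$ as in Theorem~\ref{thm:sound}. Then
\[
\tfrac12P_+(K=+1)+\tfrac12P_-(K=-1)\le\tfrac12+d\sqrt{\ln(4es)/s}.
\]
\end{lemma}

\begin{proof}
Write $T_\pm=S\pm D$, so that $\|S\|\le\rho$ and $\|D\|\le\eta$. Let $B$ be a uniformly random $s\times s$ sign matrix, and let $J$ be the all-ones $s\times s$ matrix. Consider
\[
\Sigma=\begin{pmatrix}\rho J\otimes I&J\otimes S\\ J\otimes S^\top&\rho J\otimes I\end{pmatrix}
+\begin{pmatrix}(1-\rho)I&B\otimes D\\ B^\top\otimes D^\top&(1-\rho)I\end{pmatrix}.
\]
The first summand is positive semidefinite because $\|S\|\le\rho$. The second is because $\|B\otimes D\|\le s\eta\le1-\rho$.

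Given $B$, draw a Gaussian vector with covariance $\Sigma$ independently for each label in $L$. This yields $X^1,\dots,X^s$ and $W^1,\dots,W^s$ such that $(X^i,W^j)$ has law $\mathcal N_{B_{ij}}$ for all $i,j$. Draw $a_i$ from $\tilde F(X^i)$ and $c_j$ from $\tilde G(W^j)$, independently, and put $N_{ij}=K(a_i,c_j)$. The left side of the lemma equals
\[
\Pr[N_{ij}=B_{ij}]=\frac12+\frac1{2s^2}\,\E\sum_{i,j}B_{ij}N_{ij}.
\]
By Fact~\ref{fact:count}, $N$ always lies in a fixed family $\mathcal F$ of at most $(4es)^{2d^2s}$ sign matrices. For each fixed member of $\mathcal F$, the sum is a sum of $s^2$ independent uniform signs. Its expected maximum over $\mathcal F$ is therefore at most $s\sqrt{2\ln|\mathcal F|}$, which gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:agree}]
Take $t=2$ and $\rho$ from Proposition~\ref{prop:sphere}. Choose $s\ge2d$ with $d\sqrt{\ln(4es)/s}\le\eps/8$, and take the base with $\eta=(1-\rho)/s$. Apply Theorem~\ref{thm:sound} with both error parameters equal to $\eps/8$, and Theorem~\ref{thm:games} with the resulting $\delta$. Satisfiable games give sign-rank at most $5$ by Lemma~\ref{lem:complete}.

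Suppose that the game has value at most $\delta$, and let $M$ have complexity at most $d$. For an edge covered by Theorem~\ref{thm:sound}, use \eqref{eq:s2} with $\sigma=-b$ and then \eqref{eq:s1}:
\[
\Pr_{\mathcal T_b^{\pi_e}}[M_e=b]\le P_b(K=b)+P_b([\Gamma]^2\setminus H)+\eps/8\le P_b(K=b)+3\eps/8 .
\]
By Lemma~\ref{lem:plant}, the average over $b$ is at most $1/2+\eps/2$. The remaining edges add at most $\eps/8$, which leaves room for rounding the weights.
\end{proof}

\subsection{Hardness of Sign-Rank}

\begin{proposition}\label{prop:pentagon}
There is a $(2,2,\rho,1)$-base for some $\rho<1$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the vertex set of a regular pentagon centered at the origin, and let $\Omega=\Lambda\cup-\Lambda$. Identify $x\in\Omega$ with the set of vertices on which it is positive. The ten vectors are then the ten arcs of two or three consecutive vertices.

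To sample $\mu_+$, pick $w_1,w_2$ uniformly and independently. If they differ, let $x$ be the shortest arc that contains both. If they are equal, choose the length $2$ or $3$ uniformly, and let $x$ be a uniform arc of that length containing them. The arc has length $3$ with probability $\frac25+\frac1{10}=\frac12$. By rotational symmetry, $x$ is uniform on $\Omega$. To sample $\mu_-$, negate $x$.

Properties (B1) and (B2) are now clear. Under $\mu_+$, two arcs that share a vertex $w$ are both adjacent to the pair $(w,w)$ in the support. So $\mu_+$ and $\mu_-$ are connected, which gives (B3).
\end{proof}

The soundness argument is a version of the rectangle bound for sign-rank~\cite{APPRS05,HHPTZ22}.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Use the base of Proposition~\ref{prop:pentagon}, so that satisfiable games give sign-rank at most $2$. Apply Theorem~\ref{thm:sound} with $\eps=1/4$ and $\xi=\frac14(2\Gamma^2)^{-1/(1-\rho)}$.

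Suppose that the game has value at most $\delta$ and that $M$ has complexity at most $d$. Fix an edge covered by the theorem. By \eqref{eq:s1} with $b=0$, some $(a,c)\in H$ has $\E\tilde F_a\cdot\E\tilde G_c\ge1/(2\Gamma^2)$. Let $\sigma=K(a,c)$. Fact~\ref{fact:reverse} gives $P_{-\sigma}(a,c)\ge4\xi$. By \eqref{eq:s2}, $M_e$ takes the value $\sigma$ with positive probability under $\mathcal T_{-\sigma}^{\pi_e}$. So $M$ violates a specified entry.
\end{proof}

\subsection{Hardness of \textsc{Ordinal Embedding}}

\begin{proof}[Proof of Theorem~\ref{thm:triplets}]
Start from a weighted partial sign matrix. Create an item $y$ for each column $y$, and two items $z^+,z^-$ for each row $z$. Replace an entry $(z,y)$ of sign $b$ by the triplet $(y,z^b,z^{-b})$ of the same weight.

For a satisfiable game, Lemma~\ref{lem:complete} represents the columns by points and the rows by halfspaces. The space is $\R^4$ for the base of Proposition~\ref{prop:sphere}, and $\R^2$ for that of Proposition~\ref{prop:pentagon}. Place $z^+$ inside the halfspace of $z$, and $z^-$ at its mirror image. Every triplet is then satisfied.

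Conversely, given a map $\phi$ to $\R^d$, set $M(z,y)=+1$ if
\[
D(\phi(y),\phi(z^+))<D(\phi(y),\phi(z^-)),
\]
and $M(z,y)=-1$ otherwise. The value of $M$ is at least the weight that $\phi$ satisfies. The displayed condition is a Boolean combination of strict polynomial inequalities that depend only on $D$. Expanding each polynomial in monomials of $\phi(y)$ writes it as an inner product of a row vector and a column vector. Subtracting a small positive constant removes the zeros, at the cost of one more dimension. So $M$ has complexity at most some $d'$ that depends only on $D$. Both parts follow from the two preceding proofs, applied with $d'$.
\end{proof}

\section{Analysis of the Reduction}\label{sec:analysis}

It remains to prove Theorem~\ref{thm:sound}. We first replace the vectors of a solution by finitely many buckets, chosen for each vertex without reference to its edges. We then pass to Gaussian space on every edge that has no common influential label, and finally show that few edges have one.

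\subsection{Bucketing}

A \emph{source} in $\R^d$ is a random variable $Z$ together with random vectors $p_1,p_2,\ldots\in\R^d$ that are independent and identically distributed given $Z$, with an absolutely continuous conditional law. It is \emph{$\theta$-expanding} if, for every $k\le d$ and every measurable $A\subseteq(\R^d)^k$,
\[
\Pr[(p_1,\dots,p_k)\in A\text{ and }(p_{k+1},\dots,p_{2k})\in A]\le\Pr[(p_1,\dots,p_k)\in A]^{1+\theta}.
\]
The image of a $\theta$-expanding source under a surjective linear map is again one.

All hyperplanes below pass through the origin. The \emph{cells} of a finite set of hyperplanes are the components of its complement. They are open convex cones. Let $C(p)$ be the cell containing $p$, which is defined almost surely. Call a tuple $(p_1,\dots,p_d)$ \emph{flat} if some hyperplane meets all of $C(p_1),\dots,C(p_d)$. Equivalently, $\det(q_1,\dots,q_d)=0$ for some choice of $q_i\in C(p_i)$.

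\begin{lemma}[Few tuples are flat]\label{lem:flat}
For all $d\ge1$ and $\theta,\eps>0$ there is $N$ such that, for every $\theta$-expanding source in $\R^d$, some set of at most $N$ hyperplanes makes $(p_1,\dots,p_d)$ flat with probability at most $\eps$.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=1$, take the hyperplane $\{0\}$. Let $d\ge2$, and let an integer $m$ and a number $\eps'>0$ be parameters.

\emph{Bucketing the slopes.} A $(d-1)$-tuple $\mathbf p$ defines the linear form $n_{\mathbf p}(v)=\det(\mathbf p,v)$. For each fixed $v\ne0$, absolute continuity gives $n_{\mathbf p}(v)\ne0$ almost surely. So the slope $n_{\mathbf p}(e_2)/n_{\mathbf p}(e_1)$ is defined almost surely and has no atoms. Choose $c_1<\dots<c_{m-1}$ that cut its distribution into $m$ intervals of probability $1/m$ each. Put
\[
\mathcal V=\{e_1\}\cup\{e_2-c_\ell e_1:\ell<m\}.
\]
If a linear form $h$ is nonzero at every vector of $\mathcal V$, its \emph{type} is the interval containing $h(e_2)/h(e_1)$. The type is determined by the signs of $h$ on $\mathcal V$, and it does not change when $h$ is scaled. By expansion, two disjoint $(d-1)$-tuples from the source give forms of the same type with probability at most $m\cdot m^{-1-\theta}=m^{-\theta}$.

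\emph{The hyperplanes.} For each $v\in\mathcal V$, apply the induction hypothesis with error $\eps'$ to the image of the source in $\R^d/\R v$. Take the preimages of all the resulting hyperplanes.

Call $\mathbf p=(p_1,\dots,p_{d-1})$ \emph{regular} if $\det(\mathbf q,v)\ne0$ for all $v\in\mathcal V$ and all $\mathbf q\in\prod_iC(p_i)$. By construction, $\mathbf p$ is regular with probability at least $1-m\eps'$. We claim:
\begin{quote}
$(*)$ If $\mathbf p$ is regular and the kernel of a nonzero form $h$ meets every $C(p_i)$, then $h$ has the same type as $n_{\mathbf p}$.
\end{quote}
Indeed, choose $q_i\in C(p_i)\cap\ker h$. These vectors are linearly independent by regularity, so $h$ is a nonzero multiple of $n_{\mathbf q}$. The product of the cells is connected and the determinants do not vanish on it. Hence $n_{\mathbf q}$ and $n_{\mathbf p}$ have the same signs on $\mathcal V$.

\emph{Counting flat tuples.} Let $\beta$ be the probability of a flat $d$-tuple. Draw $y$ and $p_i^0,p_i^1$ for $i<d$ from the source, all independent given $Z$. For $\omega\in\{0,1\}^{d-1}$, let $\mathbf p^\omega=(p_i^{\omega_i})_{i<d}$. Doubling one coordinate at a time and applying Cauchy--Schwarz $d-1$ times shows that all the tuples $(\mathbf p^\omega,y)$ are flat with probability at least $\beta^{2^{d-1}}$.

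Suppose that this happens, and that all the $(d-1)$-subtuples of these tuples are regular. Let $h_\omega$ be a nonzero form whose kernel meets the cells of $(\mathbf p^\omega,y)$. If $\omega$ and $\omega'$ differ in one position, the two tuples share $d-1$ vectors. By $(*)$, $h_\omega$ and $h_{\omega'}$ then have the same type. So all the $h_\omega$ have the same type. By $(*)$ again, so do the forms of the disjoint tuples $\mathbf p^{0\cdots0}$ and $\mathbf p^{1\cdots1}$. Therefore
\[
\beta^{2^{d-1}}\le m^{-\theta}+d\,2^{d-1}m\,\eps'.
\]
Choose first $m$ and then $\eps'$ so that the right side is at most $\eps^{2^{d-1}}$.
\end{proof}

\begin{corollary}\label{cor:cross}
For all $d,\theta,\eps$ there is $N$ such that every $\theta$-expanding source in $\R^d$ admits at most $N$ hyperplanes for which
\[
\E_Z\Big[\max_{q\ne0}\ \Pr[\,q^\perp\text{ meets }C(p_1)\mid Z\,]\Big]\le\eps .
\]
The bound persists if more hyperplanes are added.
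\end{corollary}

\begin{proof}
If the maximum equals $\beta(Z)$, then $(p_1,\dots,p_d)$ is flat with conditional probability at least $\beta(Z)^d$. Apply Lemma~\ref{lem:flat} with error $\eps^d$, and use Jensen's inequality. Adding hyperplanes only shrinks the cells.
\end{proof}

We now bucket a solution. A function with values in $\Delta_\Gamma$ is viewed as a randomized choice of bucket.

\begin{theorem}\label{thm:bucket}
For every base, $d$ and $\eps>0$ there is $\Gamma$ such that the following holds for every game and every $M$ of complexity at most $d$. There are functions $F^u\colon\Omega^L\to\Delta_\Gamma$ for $u\in U$ and $G^v\colon\Lambda^R\to\Delta_\Gamma$ for $v\in V$. For each edge $e=(u,v)$ there are a $\Gamma\times\Gamma$ sign matrix $K$ of complexity at most $d$ and a set $H\subseteq[\Gamma]^2$ such that
\begin{enumerate}
\item if $(a,c)\in H$ and $F^u_a(x)\,G^v_c(w)>0$, then $M_e(x,w)=K(a,c)$;
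\item $\sum_{(a,c)\in H}\E_{\mathcal T_b^{\pi_e}}[F^u_a(x)\,G^v_c(w)]\ge1-\eps$ for each $b\in\{+,-,0\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
First consider one of the $d$ inner products $\ip fg$ that define $M$. Let $p$ be $f(u,x)$ plus an independent uniform point of a small ball, and define $q$ from $g(v,w)$ in the same way. We take the ball so small that no sign of an inner product changes.

\emph{Rows.} Fix $u$ and $b$. Let $Z=(w_{i,k})_{i\in L,k\in[t]}$ be the variables drawn in the first step of the test. Drawing $x$, and then $p$, repeatedly given $Z$ defines a source that does not depend on any edge.

This source is expanding. Indeed, draw $w\in\Lambda^t$ and then $k$ independent copies of $x\in\Omega$ given $w$, according to $\mu_b$. The pair formed by the $k$-tuple and $w$ is connected, because $\mu_b$ is connected and every $x$ in its support gives a constant tuple. For a set $A\subseteq(\R^d)^k$, let $\varphi$ be the probability that the perturbed vectors of $k$ given rows lie in $A$. Fact~\ref{fact:sse}, applied to $\varphi$, gives the expansion inequality. The exponent $\theta$ depends only on the base and $d$.

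Apply Corollary~\ref{cor:cross} with error $\eps/(2d)$ for each of the three values of $b$. Take all these hyperplanes together with the coordinate hyperplanes, at most $N_1$ in total, and let $C(p)$ denote the cells. The closure of each cell is a pointed cone. Each of its extreme rays lies on the intersection of $d-1$ independent hyperplanes from the set, so all the extreme rays lie on at most $N_1^d$ lines.

\emph{Columns.} Fix $v$. The law of $q$ depends on neither the edge nor $b$. Independent copies of $q$, with constant $Z$, form a $1$-expanding source. Apply Corollary~\ref{cor:cross} with error $\eps/(2dN_1^d)$, and let $C'(q)$ denote the cells.

\emph{An edge.} Draw $(x,w)$ from $\mathcal T_b^{\pi_e}$. Given $Z$, the vectors $p$ and $q$ are independent. So $q^\perp$ meets $C(p)$ with probability at most $\eps/(2d)$. By a union bound over the $N_1^d$ lines, the probability that $z^\perp$ meets $C'(q)$ for some extreme ray $z$ of $C(p)$ is also at most $\eps/(2d)$.

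Suppose that neither event occurs. Then $\ip\cdot q$ has one sign on $C(p)$, say positive. Each extreme ray $z$ has $\ip zq\ge0$. Since $z^\perp$ misses $C'(q)$, the form $\ip z\cdot$ is positive on all of $C'(q)$. Every point of $C(p)$ is a nonzero nonnegative combination of the extreme rays. So the inner product has one sign on all of $C(p)\times C'(q)$.

\emph{The buckets.} Do this for each of the $d$ inner products. The bucket of a row or column is the list of its $d$ cells, and $F^u(x)$ and $G^v(w)$ are the laws of the buckets. Their number $\Gamma$ is bounded in terms of the base, $d$ and $\eps$; we add empty buckets to reach exactly $\Gamma$. Let $H$ consist of the pairs of buckets on which all $d$ inner products have constant sign. Choose a generic point in each cell, and define $K$ by applying $\Phi$ to the signs of the inner products of these points. The first claim holds by the definition of $H$, and the second by a union bound over the $d$ inner products.
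\end{proof}

\subsection{Soundness of the Dictatorship Test}

The next lemma is a standard use of the invariance principle~\cite{MOO10,Mos10}. We give the proof because the same pair of Gaussian functions must serve all three distributions. Write $\E_b$ for expectation under $\mu_b^{\otimes L}$.

\begin{lemma}\label{lem:gauss}
For every base, $\Gamma$ and $\xi>0$ there are $k$ and $\tau>0$ such that the following holds for all $L$. Let $F\colon\Omega^L\to\Delta_\Gamma$ and $G\colon(\Lambda^t)^L\to\Delta_\Gamma$ satisfy
\[
\min\{\Inf_i^{\le k}(F),\Inf_i^{\le k}(G)\}\le\tau\qquad\text{for all }i\in L.
\]
Then there are $\Delta_\Gamma$-valued functions $\tilde F,\tilde G$ such that, for all $a,c\in[\Gamma]$ and $b\in\{+,-,0\}$,
\[
\big|\E_b[F_aG_c]-\E_{\mathcal N_b}[\tilde F_a\tilde G_c]\big|\le\xi .
\]
\end{lemma}

\begin{proof}
For scalar multilinear polynomials $\varphi,\psi$, let $\hat\varphi_S,\hat\psi_S$ be the coefficient vectors of $\varphi_S,\psi_S$. Then
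\begin{equation}\label{eq:bilinear}
\E_b[\varphi\psi]=\sum_{S\subseteq L}\ip{\hat\varphi_S}{T_b^{\otimes S}\hat\psi_S},
\qquad
|\ip{\hat\varphi_S}{T_b^{\otimes S}\hat\psi_S}|\le\rho^{|S|}\|\varphi_S\|_2\|\psi_S\|_2 .
\end{equation}
This identity uses only second moments. It therefore still holds if some coordinates are replaced by those of $\mathcal N_b$.

\emph{Smoothing.} Choose $\gamma>0$ so that $\rho^j(1-(1-\gamma)^{2j})\le\xi/3$ for all $j\ge0$. Then choose $k$ so that $\rho^k\le\xi/3$ and $(1-\gamma)^{2k}\le\xi^2/108$. Put
\[
Q=\sum_{|S|\le k}(1-\gamma)^{|S|}F_S,\qquad Q'=\sum_{|S|\le k}(1-\gamma)^{|S|}G_S .
\]
By \eqref{eq:bilinear} and Cauchy--Schwarz, $|\E_b[F_aG_c]-\E_b[Q_aQ'_c]|\le\xi/3$. Without the restriction $|S|\le k$, both sums would take values in $\Delta_\Gamma$. So for $\Psi(y)=\dist(y,\Delta_\Gamma)^2$, both $\E\Psi(Q)$ and $\E\Psi(Q')$ are at most $\xi^2/108$.

\emph{Decoupling.} For a parameter $\tau_1>0$, let $J$ be the set of $i$ at which $\Inf_i^{\le k}(F)$ or $\Inf_i^{\le k}(G)$ exceeds $\tau_1$. Then $|J|\le2k/\tau_1$. Replacing $\mu_b$ by $\mu_0$ on the coordinates in $J$ deletes the terms of \eqref{eq:bilinear} with $S\cap J\ne\emptyset$. This changes $\E_b[Q_aQ'_c]$ by at most
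\[
\sum_{i\in J}\big(\Inf_i^{\le k}(F)\,\Inf_i^{\le k}(G)\big)^{1/2}\le2k\sqrt\tau/\tau_1 .
\]
Once $\tau_1$ is fixed, we choose $\tau$ to make this at most $\xi/3$.

\emph{Invariance.} Now replace the coordinates outside $J$ by those of $\mathcal N_b$. This does not change $\E[Q_aQ'_c]$ or the $2$-norms of $Q$ and $Q'$. We bound its effect on $\E\Psi(Q)$; the argument for $Q'$ is the same.

The gradient of $\Psi$ is $2$-Lipschitz. Let $\Psi_h$ be the convolution of $\Psi$ with a Gaussian of covariance $h^2I$. Then $|\Psi_h-\Psi|\le\Gamma h^2$, and the third derivatives of $\Psi_h$ are bounded in terms of $\Gamma$ and $h$. Fix $h$ with $2\Gamma h^2\le\xi^2/108$.

Replace one coordinate $i\notin J$ at a time. Write $Q=A+B$, where $A$ does not involve coordinate $i$ and $B$ is linear in it, and expand $\Psi_h(A+B)$ around $A$. The terms of order at most two have the same expectation before and after the replacement. By Fact~\ref{fact:moment}, the remainder contributes at most $C\,\Inf_i^{\le k}(F)^{3/2}$, where $C$ depends on neither $L$ nor $\tau_1$. The sum over $i\notin J$ is at most $Ck\sqrt{\tau_1}$. Choose $\tau_1$ to make this at most $\xi^2/108$. After the replacement, $\E\Psi(Q)$ and $\E\Psi(Q')$ are then at most $(\xi/6)^2$.

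\emph{Rounding.} Project $Q$ and $Q'$ to the nearest points of $\Delta_\Gamma$. Each moves by at most $\xi/6$ in $2$-norm, and all four functions have $2$-norm at most $1$. So $\E[Q_aQ'_c]$ changes by at most $\xi/3$. Finally, average each projected function over its coordinates in $J$. The two sides are independent on $J$, so this leaves the expectation of the product unchanged. The resulting functions $\tilde F,\tilde G$ do not depend on $b$, and the three errors sum to at most $\xi$.
\end{proof}

\subsection{Soundness of the Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:sound}]
Take $\Gamma$, $F^u$ and $G^v$ from Theorem~\ref{thm:bucket}. Take $k$ and $\tau$ from Lemma~\ref{lem:gauss} with error $\xi/\Gamma^2$, and set $\delta=\eps\tau^2/(tk)^2$.

For an edge $e=(u,v)$, regard $G^v$ as a function $G^e$ on $(\Lambda^t)^L$ that ignores the discarded variables. Call $e$ \emph{influential} if both $\Inf_i^{\le k}(F^u)$ and $\Inf_i^{\le k}(G^e)$ exceed $\tau$ for some $i$.

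If $e$ is not influential, Lemma~\ref{lem:gauss} gives $\tilde F$ and $\tilde G$. The distribution $P_b$ is then within $\xi$, in $\ell_1$ distance, of the law of the pair of buckets under $\mathcal T_b^{\pi_e}$. The second claim of Theorem~\ref{thm:bucket} gives \eqref{eq:s1}, and the first gives \eqref{eq:s2}.

It remains to show that at most a fraction $\eps$ of the edges are influential. Define the lists
\[
A_u=\{i:\Inf_i^{\le k}(F^u)>\tau\},\qquad A_v=\{j:\Inf_j^{\le tk}(G^v)>\tau/t\}.
\]
Their sizes are at most $k/\tau$ and $t^2k/\tau$. A set $S\subseteq R$ with $|\pi_e(S)|\le k$ has at most $tk$ elements, so
\[
\Inf_i^{\le k}(G^e)=\sum_{\substack{S\subseteq R:\ i\in\pi_e(S)\\ |\pi_e(S)|\le k}}\|G^v_S\|_2^2\le\sum_{j\in\pi_e^{-1}(i)}\Inf_j^{\le tk}(G^v).
\]
Hence every influential edge has some $j\in A_v$ with $\pi_e(j)\in A_u$. Label each vertex by a uniform element of its list, or arbitrarily if the list is empty. Each influential edge is satisfied with probability at least $\tau^2/(tk)^2$. Since the game has value at most $\delta$, the fraction of influential edges is at most $\delta(tk)^2/\tau^2=\eps$.
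\end{proof}

\section*{Conclusion}

Exact realizability in a small dimension gives no computational advantage over guessing, however large a constant dimension the algorithm may use. Three questions remain. First, can the promise in Theorems~\ref{thm:agree} and~\ref{thm:triplets} be strengthened to rank $2$ and to the line? Second, we treat only constant $d$, whereas the general upper bound is $n-1$, so hardness for polynomial $d$ is open. Finally, we do not know how to fill in the unspecified entries of our matrices. Whether the sign-rank of a full matrix is hard to approximate within every constant factor is therefore not settled here; an $O(n/\log n)$-approximation is given in~\cite{AMY16}.

\end{document}
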